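\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\ind{\operatorname{ind}}
\def\Vol{\operatorname{Vol}}
\def\bn{\overline{\nabla}}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cL{\mathcal L}
\def\m{\mathfrak m}

\begin{document}
\title[Compactness without a volume bound]{Compactness of $f$-minimal hypersurfaces with bounded $f$-index and no volume bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^{n+1}$ be a complete smooth metric measure space with $Ric_f\geq\kappa>0$. We show, in every dimension, that the $f$-index of a properly embedded $f$-minimal hypersurface bounds its weighted volume. For $2\leq n\leq6$ it follows that an index bound alone gives smooth compactness; this applies in particular to self-shrinkers. For $3\leq n\leq5$ we also prove that the total curvature and the Betti numbers of a closed embedded minimal hypersurface in any closed manifold are bounded linearly by its volume plus its index. This yields the conjecture of Schoen and Marques--Neves in ambient dimensions four, five and six.
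\end{abstract}
\maketitle

\section{Introduction}

Let $(M^{n+1},g)$, $n\geq 2$, be a complete connected Riemannian manifold with Levi-Civita connection $\bn$, and let $f\in C^\infty(M)$. The smooth metric measure space $(M,g,e^{-f}dv_g)$ has Bakry--\'Emery Ricci tensor $Ric_f=Ric+\bn^2f$. A hypersurface $\Sigma$ with unit normal $\nu$ is \emph{$f$-minimal} if $H=\langle\bn f,\nu\rangle$, that is, if it is critical for
\[
\Vol_f(\Sigma)=\int_\Sigma e^{-f}dv .
\]
Its Morse index for this functional is the \emph{$f$-index} $\ind_f(\Sigma)$. Constant $f$ gives minimal hypersurfaces. The weight $f=|x|^2/4$ on $\R^{n+1}$, for which $Ric_f=\frac12g$, gives the self-shrinkers of mean curvature flow. All hypersurfaces below are smooth, nonempty and without boundary. They may be one-sided.

Colding--Minicozzi \cite{CM1} proved compactness for self-shrinkers in $\R^3$ of bounded genus and area growth. Sharp \cite{Sh} proved it for minimal hypersurfaces of bounded index and volume in closed manifolds with $Ric>0$. Barbosa, Sharp and Wei extended Sharp's theorem as follows.

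\begin{thm}[\cite{BSW}]\label{bsw}
Suppose that $2\leq n\leq6$ and $Ric_f\geq\kappa>0$. For given $I$ and $\Lambda$, the complete embedded $f$-minimal hypersurfaces with $\ind_f\leq I$ and $\Vol_f\leq\Lambda$ form a compact set for smooth convergence on compact subsets of $M$.
\end{thm}

For surfaces in a closed three-manifold of positive scalar curvature, with $f$ constant, Chodosh--Ketover--M\'aximo \cite{CKM} showed that the index bounds the area. Caniato \cite{Can} recently made that bound linear for orientable two-sided surfaces. For $n\geq3$, the compactness and finiteness theorems known to us, such as those of \cite{Sh,BSW,CKM,Song}, all assume a volume bound. Our main theorem removes it, and assumes nothing about $M$ at infinity.

\begin{thm}\label{main}
Suppose that $2\leq n\leq6$ and $Ric_f\geq\kappa>0$. For every $I$, the space of properly embedded $f$-minimal hypersurfaces with $\ind_f\leq I$ is compact in the smooth topology: every sequence in it has a subsequence converging smoothly on compact sets, with multiplicity one, to a member of the space. The weighted volumes converge as well.
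\end{thm}

A complete hypersurface of finite weighted volume is proper \cite{CMZ}, so Theorem \ref{main} contains Theorem \ref{bsw}. We deduce it from an estimate that holds in all dimensions.

\begin{thm}\label{vol}
Suppose that $Ric_f\geq\kappa>0$. Every properly embedded $f$-minimal hypersurface $\Sigma$ is connected and has finite weighted volume. Moreover, with $C=C(M,g,f)$,
\[
\Vol_f(\Sigma)\leq C\,(1+\ind_f(\Sigma))^{\gamma_n},\qquad
\gamma_n=\begin{cases}\frac1{n-1},&2\leq n\leq5,\\[2pt] \frac2n,&n\geq6.\end{cases}
\]
\end{thm}

A proper self-shrinker has Euclidean volume growth \cite{DX}, so its entropy is its normalised Gaussian volume \cite[Lemma 7.10]{CM2}. Hence we obtain the following.

\begin{corr}
A properly embedded self-shrinker $\Sigma\subset\R^{n+1}$ has entropy at most $C(n)(1+\ind_f(\Sigma))^{\gamma_n}$. For $2\leq n\leq6$, those of $f$-index at most $I$ form a smoothly compact set.
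\end{corr}

One would like compactness to be effective, with the index controlling curvature and topology at the correct rate. Schoen and Marques--Neves conjectured that $b_1(\Sigma)\leq C\ind(\Sigma)$ for closed embedded minimal hypersurfaces of a fixed closed manifold with $Ric>0$; see \cite{ACS,Song}. This is known for special ambient metrics, for example by \cite{Sav,ACS}, and for $n=2$ by \cite{Can}. In any closed manifold with $n\leq6$, Song \cite{Song} bounded the Betti numbers by $C(1+\ind)$, with $C$ depending on a volume bound. Caniato proved the additive bound $C(\Vol+\ind)$ for $n=2$ and asked whether it holds for $3\leq n\leq6$. We prove it for $3\leq n\leq 5$.

\begin{thm}\label{tot}
Let $(M^{n+1},g)$ be any closed Riemannian manifold with $3\leq n\leq5$. There is $C=C(M,g)$ such that every closed embedded minimal hypersurface satisfies
\[
\sum_{j=0}^nb_j(\Sigma)+\int_\Sigma|A|^n\leq C\big(\Vol(\Sigma)+\ind(\Sigma)\big),
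\]
where the Betti numbers are taken over any field.
\end{thm}

\begin{corr}\label{smn}
Let $M$ be closed, $3\leq n\leq5$ and $Ric_f>0$. With $C=C(M,g,f)$, every closed embedded $f$-minimal hypersurface satisfies
\[
C^{-1}(1+\ind_f(\Sigma))\leq\int_\Sigma(1+|A|^n)\,dv\leq C(1+\ind_f(\Sigma))
\]
and $\sum_jb_j(\Sigma)\leq C(1+\ind_f(\Sigma))$. In particular, if $\Sigma$ is two-sided then $b_1(\Sigma)\leq C\ind_f(\Sigma)$.
\end{corr}

The first inequality in Corollary \ref{smn} is the known upper bound for the index \cite{CT,BSW}. It shows that the second is optimal up to the constant.

\begin{rem}
Two questions are left open. First, we do not prove Theorem \ref{tot} for $n=6$. Our argument needs $n(n-2)<4(n-1)$, and so the stable Bernstein theorem in $\R^7$ announced in \cite{HLW} is not enough to extend it. That theorem does improve $\gamma_6$ to $\frac15$, by Case 1 of \S\ref{cases}, but none of the results above uses it. Second, we do not know the best exponent in Theorem \ref{vol}. For $n\leq 6$ it is at least $\frac1{n+1}$, since closed manifolds with bumpy metrics contain minimal hypersurfaces of index $p$ and volume comparable to $p^{1/(n+1)}$ \cite{Zhou,MN,LMN}.
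\end{rem}

The idea is that a hypersurface of large volume consists mostly of closely packed sheets. The gap between neighbouring sheets is nearly a positive Jacobi field, which is incompatible with $Ric_f>0$. The index controls the region where this picture fails. The stability radius and the division into sheeted and non-sheeted parts are taken from Song \cite{Song}. We measure the gap by a variant of the two-point function of Andrews \cite{And} and Brendle \cite{Bre}. The control at infinity is a variant of the Reilly formula argument of Choi--Wang \cite{CW}. Section \ref{prelim} contains preliminaries, Section \ref{proof} proves Theorems \ref{main} and \ref{vol}, and Section \ref{lower} proves Theorem \ref{tot}.

\section{$f$-minimal hypersurfaces}\label{prelim}

Let $\Sigma$ be a properly embedded $f$-minimal hypersurface, and write $I=\ind_f(\Sigma)$. Integrals over $\Sigma$ are taken against $e^{-f}dv$, and $|E|$ denotes the weighted volume of $E\subset\Sigma$. We write $\nabla$ for the connection on $\Sigma$, $A(X,X)=\langle\bn_X\nu,X\rangle$, and $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$. Balls $B_r(p)$ are balls of $M$.

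Fix a compact set $K\subset M$, and fix $r_0\in(0,1]$ so small that balls of radius $10r_0$ centred in $K$ are nearly Euclidean after rescaling. The hypersurface is two-sided in each such ball. Unless stated otherwise, constants $c,C>0$ depend on $(M,g,f)$, $K$ and $r_0$, but not on $\Sigma$.

\subsection{Variational properties}
The hypersurface $\Sigma$ is minimal for $\tilde g=e^{-2f/n}g$, with volume $\Vol_f(\Sigma)$ and index $I$. Near $K$, its second fundamental form $\tilde A$ in that metric satisfies $1+|A|\asymp1+|\tilde A|$; see \cite[\S2]{BSW}. The monotonicity formula gives
\begin{equation}\label{mono}
|\Sigma\cap B_r(p)|\leq Cr^n|\Sigma|\qquad(p\in K,\ r\leq r_0).
\end{equation}
We call a set $U\subset M$ \emph{stable} if the second variation of $\Vol_f$ is nonnegative on normal fields compactly supported in the interior of $U$. At most $I$ members of a disjoint family of sets are unstable.

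\subsection{The stability radius}
Put $s(p)=\sup\{r\leq r_0:B_r(p)\text{ is stable}\}$. This function is positive and $1$-Lipschitz. We use the following known results.

\smallskip
(a) If $2\leq n\leq5$, then at points of $\Sigma$ near $K$
\begin{equation}\label{curv}
|A|\leq Cs^{-1},\qquad|\nabla A|\leq Cs^{-2}.
\end{equation}
No volume bound is needed. This follows by blow-up and elliptic regularity from the flatness of complete two-sided stable minimal hypersurfaces in $\R^{n+1}$ \cite{Sch,CL,CLMS,Maz}.

(b) In every dimension, if $p\in K$ and $2r\leq s(p)$, then
\begin{equation}\label{ssy}
\int_{\Sigma\cap B_r(p)}\big(|\tilde A|^4+|\nabla|\tilde A||^2\big)\leq Cr^{-4}|\Sigma\cap B_{2r}(p)|.
\end{equation}
The first term is estimated in \cite[Theorem 1]{SSY}. The second is then estimated by integrating Simons' inequality against a cutoff.

(c) A stable immersed minimal surface in $\R^3\setminus\{0\}$ that is complete away from the origin has a plane as its closure \cite{MPR}.

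(d) For an annulus $\cA=\{\alpha\leq d(p,\cdot)<\beta\}$ with $0\leq\alpha<\beta$, write $2\cA=\{\alpha/2\leq d(p,\cdot)<2\beta\}$. For every finite non-atomic measure $\omega$ on $K$ and every $k\geq1$, there are annuli $\cA_1,\dots,\cA_k$ centred in $K$ such that the $2\cA_i$ are disjoint and $\omega(\cA_i)\geq c\,\omega(K)/k$. This is \cite[Theorem 1.1]{GNY}, applied in a compact neighbourhood of $K$. If that theorem places a centre outside $K$, we simply enlarge the compact set on which our constants depend; the estimates below hold for all centres in such a neighbourhood.

\begin{lem}\label{cover}
The set $K$ is covered by finitely many balls $B_i=B_{s_i/10}(p_i)$, where $p_i\in K$ and $s_i=s(p_i)$, whose doubles $2B_i$ have bounded overlap. For $t\geq1$ and $\rho>0$,
\[
\sum_{s_i\leq\rho}s_i^t\leq C(1+I)\rho^t .
\]
\end{lem}
\begin{proof}
By Vitali's lemma we can choose the cover so that the balls $B_{s_i/50}(p_i)$ are disjoint. The overlap is bounded because $s$ is $1$-Lipschitz. Consider the indices with $\rho/2<s_i\leq\rho$. If $2\rho>r_0$, there are at most $C$ of them. Otherwise the balls $B_{2\rho}(p_i)$ are unstable and each meets at most $C$ of the others, so there are at most $CI$ of them. Now sum over dyadic scales.
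\end{proof}

\subsection{A two-point curvature}
For $x,y\in\Sigma$ with $x$ near $K$ and $0<d(x,y)<r_0$, set
\[
\xi=\exp_x^{-1}y,\qquad a=\langle\xi,\nu(x)\rangle,\qquad D=|\xi|^2,\qquad
\mu(x)=\sup_y\frac{2|a|}{D+a^2}.
\]
For $\lambda\geq\max\{\mu(x),1/r_0\}$, the two open ellipsoids $\{\lambda(|\xi|^2+a^2)<2|a|\}\subset T_xM$ are tangent to $\Sigma$ at $x$ and contain no point of $\exp_x^{-1}\Sigma$. Each contains a tangent ball of radius $1/(2\lambda)$. We use these ellipsoids rather than balls because the far pole of each has its centre of curvature at $x$. This removes a term $-|A|^2$ from Lemma \ref{two} below.

\begin{lem}\label{pack}
For $p\in K$ and $\rho\leq r_0$ we have $\int_{\Sigma\cap B_\rho(p)}\min\{\mu^{-1},\rho\}\leq C\rho^{n+1}$. In particular,
\[
|\{\mu\leq\lambda\}\cap B_\rho(p)|\leq C\lambda\rho^{n+1}\qquad\text{for }\lambda\geq1/\rho.
\]
\end{lem}
\begin{proof}
Let $\lambda(x)=\max\{\mu(x),1/\rho\}$. The two geodesic balls of radius $c/\lambda(x)$ tangent to $\Sigma$ at $x$ lie in the images of the ellipsoids. So for $|t|<c/\lambda(x)$, the point $x$ is the unique nearest point of $\Sigma$ to $\exp_x(t\nu)$. The normal exponential map is therefore injective on the union of these segments. Letting $y\to x$ gives $|A|\leq\sqrt n\,\mu$, so its Jacobian is at least $\frac12$ if $c$ is small. The image lies in $B_{2\rho}(p)$.
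\end{proof}

\section{Proof of main theorem}\label{proof}

In this section $Ric_f\geq\kappa>0$. Then $M$ has finite weighted volume \cite{WW}. We add a constant to $f$ so that $d\m=e^{-f}dv_g$ is a probability measure. It satisfies the Poincar\'e inequality $\operatorname{Var}_\m(G)\leq\kappa^{-1}\int|\bn G|^2d\m$ \cite{BE}. Fix $o\in M$ and cutoffs $0\leq\eta_R\leq1$ with $\eta_R=1$ on $B_R(o)$, $\eta_R=0$ outside $B_{2R}(o)$, and $|\bn\eta_R|\leq1/R$.

\subsection{No weighted volume escapes to infinity}

\begin{prop}\label{tight}
The hypersurface $\Sigma$ is connected and $|\Sigma|<\infty$. Every compactly supported Lipschitz function $\eta$ on $M$ satisfies
\begin{equation}\label{H-1}
\Big|\frac1{|\Sigma|}\int_\Sigma\eta-\int_M\eta\,d\m\Big|\leq\kappa^{-1/2}\|\bn\eta\|_{L^2(\m)} .
\end{equation}
\end{prop}
\begin{proof}
For $\eps>0$, minimise
\[
\frac12\int_M|\bn G|^2d\m+\frac\eps2\int_\Sigma G^2-\int_MG\,d\m
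\]
over those $G\in H^1(\m)$ whose trace lies in $L^2(\Sigma)$. The functional is coercive, by the Poincar\'e inequality and the trace inequality on one small piece of $\Sigma$. The minimiser satisfies
\begin{equation}\label{weak}
\int_M\langle\bn G,\bn\eta\rangle\,d\m+\eps\int_\Sigma G\eta=\int_M\eta\,d\m .
\end{equation}
By elliptic regularity for transmission problems, $G$ is continuous and is smooth up to $\Sigma$ from each side. It solves $\overline\Delta_fG=-1$ off $\Sigma$, and $[\partial_\nu G]=\eps G$ on $\Sigma$. Here brackets denote the jump in the direction of $\nu$.

Off $\Sigma$, put $X=\bn_{\bn G}\bn G-(\overline\Delta_fG)\bn G$. Bochner's formula gives
\[
\operatorname{div}_fX=|\bn^2G|^2+Ric_f(\bn G,\bn G)-1.
\]
Since $\Sigma$ is $f$-minimal, on each side of it $\overline\Delta_fG=\Delta_fG+\bn^2G(\nu,\nu)$. Therefore
\[
\langle X,\nu\rangle=\langle\nabla G,\nabla\partial_\nu G\rangle-A(\nabla G,\nabla G)-(\partial_\nu G)\Delta_fG .
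\]
The middle term has no jump, so $[\langle X,\nu\rangle]=\eps(|\nabla G|^2-G\Delta_fG)$. With $\eta=\eta_R$ we obtain
\[
\int_{M\setminus\Sigma}\operatorname{div}_f(\eta^2X)\,d\m
=-2\eps\int_\Sigma\big(\eta^2|\nabla G|^2+\eta G\langle\nabla\eta,\nabla G\rangle\big)
\leq\frac\eps{2R^2}\int_\Sigma G^2 .
\]
Using $|X|\leq(|\bn^2G|+1)|\bn G|$ and absorbing the Hessian term, we get
\[
\kappa\int_M\eta^2|\bn G|^2d\m\leq1+\int_M\Big(\frac{|\bn G|^2}{R^2}+\frac{2|\bn G|}R\Big)d\m+\frac\eps{2R^2}\int_\Sigma G^2 .
\]
Letting $R\to\infty$ gives $\|\bn G\|_{L^2(\m)}\leq\kappa^{-1/2}$, uniformly in $\eps$.

Set $t_\eps=\eps\int G\,d\m$. As $\eps\to0$, we have $\eps G-t_\eps\to0$ in $H^1(\m)$, and hence in $L^2_{loc}(\Sigma)$. For each fixed $\eta$, \eqref{weak} now gives
\[
\Big|t_\eps\int_\Sigma\eta-\int_M\eta\,d\m\Big|\leq\kappa^{-1/2}\|\bn\eta\|_{L^2(\m)}+o(1).
\]
Choosing one $\eta$ with $\int_\Sigma\eta>0$ shows that $t_\eps$ is bounded. Let $t$ be a subsequential limit. Taking $\eta=\eta_R$ and $R\to\infty$ shows that $t\int_\Sigma\eta_R\to1$. Thus $|\Sigma|=1/t<\infty$, and \eqref{H-1} follows.

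Finally, let $\chi$ be the indicator function of a component of $\Sigma$, and let $G$ minimise $\int_M|\bn G|^2d\m+\int_\Sigma(G-\chi)^2$. Then $\overline\Delta_fG=0$ off $\Sigma$ and $[\partial_\nu G]=G-\chi$. Since $\nabla\chi=0$, the same computation gives $\kappa\|\bn G\|^2\leq0$. So $G$ is constant and equal to $\chi$ on $\Sigma$. Hence $\Sigma$ is connected.
\end{proof}

Applying \eqref{H-1} to $\eta_R^2$ gives
\begin{equation}\label{mass}
\int_\Sigma\eta_R^2\geq\Big(\m(B_R(o))-\frac2{R\sqrt\kappa}\Big)|\Sigma| .
\end{equation}
Fix $R$ so that the bracket is at least $\frac12$ and $R^{-2}\leq\kappa/32$. For the rest of this section $K=\overline{B_{2R}(o)}$. This choice does not depend on $\Sigma$.

\subsection{A differential inequality for the gap}

\begin{lem}\label{two}
There are constants $L,T_0$ with the following property. Near $K$, on the open set $\mathcal U=\{2\mu>\max(T_0,L|A|)\}$, the function $\log\mu$ is locally semiconvex and satisfies, in the sense of distributions,
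\begin{equation}\label{diff}
\Delta_f\log\mu\geq\tfrac\kappa2+\tfrac12|\nabla\log\mu|^2 .
\end{equation}
\end{lem}
\begin{proof}
The quotient defining $\mu$ is at most $1/d(x,y)$. As $y\to x$ it is at most $|A|(x)+o(1)$, locally uniformly. Take $L\geq4$ and $T_0\geq8/r_0$. Then, locally in $\mathcal U$, $\mu$ is the maximum of a compact family of smooth functions of $x$. So $\log\mu$ is semiconvex, and the singular part of its Laplacian is nonnegative. By Alexandrov's theorem it suffices to prove \eqref{diff} at a point $x$ where $\log\mu$ has a second order Taylor expansion.

\emph{Set-up.} Let $y$ attain the supremum, and choose $\nu$ so that $a>0$. Put $\eps=1/\mu(x)\leq2/T_0$ and $\delta=2/L$, and rescale the metric so that $\mu(x)=1$. Now
\begin{itemize}
\item $|A|(x)\leq\delta$, $Ric_f\geq\kappa\eps^2$ and $\bn f=O(\eps)$;
\item the curvature of $M$ and $\bn^2f$ are $O(\eps^2)$, and their derivatives are $O(\eps^3)$.
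\end{itemize}
Choose an orthonormal basis $e_1,\dots,e_n$ of $T_x\Sigma$ with $\xi=te_n+a\nu$ and $t\geq0$. Since $D+a^2=2a$,
\[
0<a\leq1,\qquad t^2=2a(1-a)\leq\tfrac12,\qquad a\leq D\leq2a .
\]
Put $\ell=\sqrt{1-t^2}$. Let $w=F(a,D)=\log(2a)-\log(D+a^2)$, viewed as a function on $\Sigma\times\Sigma$ near $(x,y)$. At $(x,y)$,
\begin{gather*}
F_a=\frac{1-a}a=\frac{t^2}{2a^2},\qquad F_D=-\frac1{2a},\\
F''(\dot a,\dot D)=-\frac{\dot a^2}{a^2}-\frac{\dot a^2}a+\frac{(\dot D+2a\dot a)^2}{4a^2},
\end{gather*}
where $F''$ is the Hessian quadratic form. Its coefficients are $O(a^{-2})$.

Identify $T_yM$ with $T_xM$ by parallel transport. For bounded $Z=(X,Y)\in T_xM\times T_yM$, the usual Jacobi field estimates and the variation formulas for energy give
\begin{equation}\label{jac}
\begin{gathered}
\bn_Z\xi=Y-X+O(\eps^2D),\quad\bn^2_{Z,Z}\xi=O(\eps^2),\quad dD(Z)=2\langle\xi,Y-X\rangle,\\
\bn^2D(Z,Z)\leq2|Y-X|^2-2\langle R(X,\xi)\xi,X\rangle+CD(\eps^2|Y-X|+\eps^3).
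\end{gathered}
\end{equation}

\emph{First derivatives.} The function $\log\mu(x')-w(x',y')$ has a minimum, equal to zero, at $(x,y)$. Differentiating in $y'$ and using $(1-a)D\leq t^2$ shows that $T_y\Sigma$ is orthogonal to
\[
(1-2a)\nu-te_n+O(\eps^2t^2).
\]
The main term has length $\ell$. Hence $T_y\Sigma$ has an orthonormal basis $e_i'$ with
\[
e_i'-e_i=\delta_{in}v+O(\eps^2t^2),\qquad v=\frac{(2a-1)e_n-t\nu}\ell-e_n .
\]
Here
\[
|v|^2=\frac{2t^2}\ell\Big(\frac1a-\frac1{1+\ell}\Big)\leq\frac{3t^2}a .
\]
Differentiating in $x'$ gives
\begin{equation}\label{grad}
|\nabla\log\mu|\leq F_a(\delta t+C\eps^2D)+\frac ta\leq(1+C\delta+C\eps)\frac ta .
\end{equation}

\emph{Second derivatives.} With $E_i=(e_i,e_i')$, define on $\Sigma\times\Sigma$
\[
\cL\Phi=\sum_i\nabla^2\Phi(E_i,E_i)-d\Phi(\nabla f(x),\nabla f(y)).
\]
At the minimum we have
\begin{equation}\label{chain}
\Delta_f\log\mu\geq\cL w=F_a\cL a+F_D\cL D+\sum_iF''(E_ia,E_iD).
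\end{equation}
Because $\Sigma$ is $f$-minimal at both points, $\cL$ acts on functions on $M\times M$, and on $\xi$, as $\sum_i\bn^2_{E_i,E_i}-\bn_{(\bn f,\bn f)}$. We estimate the three terms of \eqref{chain} up to errors of size
\[
\mathcal E=C(\delta+\eps)\frac{t^2}{a^2}+C\eps^3 .
\]
Note that $\eps^2t/a\leq\eps t^2/a^2+\eps^3$.

For the first term, the Codazzi equation and $H=\langle\bn f,\nu\rangle$ give $\Delta_f\nu=O(\delta+\eps)$ at $x$. By \eqref{jac},
\[
\cL a=\langle\cL\xi,\nu\rangle+2\sum_i\langle\bn_{E_i}\xi,\bn_{e_i}\nu\rangle+\langle\xi,\Delta_f\nu\rangle=O(\delta+\eps).
\]
So $|F_a\cL a|\leq\mathcal E$.

For the second term, we have
\begin{gather*}
\sum_i\langle R(e_i,\xi)\xi,e_i\rangle=Ric(\xi,\xi)+O(\eps^2t^2),\\
dD(\bn f,\bn f)=2\bn^2f(\xi,\xi)+O(\eps^3D).
\end{gather*}
So \eqref{jac} and $D\geq a$ give
\[
F_D\cL D\geq-\frac{|v|^2}a+\frac1aRic_f(\xi,\xi)-\mathcal E\geq-\frac{|v|^2}a+\kappa\eps^2-\mathcal E .
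\]

For the third term, $(E_ia,E_iD)=\delta_{in}(\dot a,\dot D)+O(\delta t+\eps^2a)$, where
\[
\dot a=\langle v,\nu\rangle=-\frac t\ell,\qquad\dot D=2\langle\xi,v\rangle=2t\Big(\frac{a-1}\ell-1\Big).
\]
Both are $O(t)$. So, up to $\mathcal E$, the third term equals
\[
F''(\dot a,\dot D)=\frac{t^2}{a^2}\Big(1+\frac2\ell-\frac a{\ell^2}\Big).
\]

Adding the three terms gives
\[
\Delta_f\log\mu\geq\frac{t^2}{a^2}\Big(1-\frac{a(1-\ell)}{\ell^2(1+\ell)}\Big)+\kappa\eps^2-\mathcal E .
\]
Since $a\leq1$ and $\ell\geq1/\sqrt2$, the bracket exceeds $0.65$. Choose $L$ and $T_0$ large, use \eqref{grad}, and scale back. This proves \eqref{diff}.
\end{proof}

\begin{prop}\label{gap}
Let $\Lambda\geq\max\{T_0,L|A|\}$ be a Lipschitz function on $\Sigma\cap K$. Then
\begin{equation}\label{gapineq}
|\Sigma|\leq C\int_{\Sigma\cap K\cap\{\mu<e\Lambda\}}\big(1+|\nabla\log\Lambda|^2\big).
\end{equation}
\end{prop}
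\begin{proof}
Put $w=\log\mu$, $\chi=\min\{1,(w-\log\Lambda)_+\}$ and $\eta=\eta_R$. The function $\eta^2\chi^2$ is Lipschitz with compact support in $\mathcal U$, so we may test \eqref{diff} with it. On $\{0<\chi<1\}$ we have $\nabla\chi=\nabla w-\nabla\log\Lambda$, and elsewhere $\nabla\chi=0$ almost everywhere. Dropping the term of favourable sign,
\[
\int_\Sigma\Big(\frac\kappa2+\frac12|\nabla w|^2\Big)\eta^2\chi^2
\leq2\int_\Sigma\eta\chi|\nabla w|\big(|\nabla\eta|+\eta|\nabla\log\Lambda|\mathbf 1_{\{\mu<e\Lambda\}}\big).
\]
Young's inequality then gives
\[
\frac\kappa2\int_{\{\mu\geq e\Lambda\}}\eta^2\leq4\int_\Sigma|\nabla\eta|^2+4\int_{\{\mu<e\Lambda\}}\eta^2|\nabla\log\Lambda|^2 .
\]
By the choice of $R$, we have $\frac\kappa2\int_\Sigma\eta^2\geq\frac\kappa4|\Sigma|$ and $4\int_\Sigma|\nabla\eta|^2\leq\frac\kappa8|\Sigma|$. The claim follows.
\end{proof}

\subsection{The volume bound and compactness}\label{cases}

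\begin{proof}[Proof of Theorem \ref{vol}]
By Proposition \ref{tight}, only the estimate remains, and we may assume $I<\infty$. We apply \eqref{gapineq} with three choices of $\Lambda$. Below, $T\geq T_1$ is a parameter and $T_1\geq T_0$ is a large constant. By Lemma \ref{pack}, $|K\cap\{\mu<eT\}|\leq CT$.

\smallskip
\emph{Case 1: $3\leq n\leq5$.} Take $\Lambda=\max\{T,L'/s\}$, with $L'$ so large that $\Lambda\geq L|A|$ by \eqref{curv}. The set $\{\Lambda=T\}$ contributes at most $CT$ to \eqref{gapineq}. The set $\{\Lambda>T\}$ meets only those balls $B_i$ of Lemma \ref{cover} with $s_i\leq C/T$. In such a ball the integrand is at most $Cs_i^{-2}$, and $|B_i\cap\{\mu\leq C/s_i\}|\leq Cs_i^n$ by Lemma \ref{pack}. Hence
\[
|\Sigma|\leq CT+C\sum_{s_i\leq C/T}s_i^{n-2}\leq CT+C(1+I)T^{2-n}.
\]
Choose $T=T_1(1+I)^{1/(n-1)}$.

\smallskip
\emph{Case 2: $n\geq6$.} Take $\Lambda=\max\{T,L'|\tilde A|\}$, with $L'$ and $T_1$ so large that $\Lambda\geq L|A|$. On $\{\Lambda>T\}$ the integrand is at most $CT^{-2}(|\tilde A|^4+|\nabla|\tilde A||^2)$. By \eqref{ssy},
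\[
|\Sigma|\leq CT+CT^{-2}\sum_is_i^{-4}|\Sigma\cap2B_i| .
\]
Put $\rho=(1+I)^{-1/n}$. By bounded overlap, the terms with $s_i>\rho$ sum to at most $C\rho^{-4}|\Sigma|$. By \eqref{mono} and Lemma \ref{cover}, the others sum to at most $C(1+I)\rho^{n-4}|\Sigma|$. Thus
\[
|\Sigma|\leq CT+CT^{-2}(1+I)^{4/n}|\Sigma| .
\]
Choose $T$ to be a large multiple of $(1+I)^{2/n}$ and absorb the last term.

\smallskip
\emph{Case 3: $n=2$.} Take $\Lambda=\max\{T_0,L|A|,10^{-3}/s\}$. By \eqref{curv}, both $\Lambda$ and $|\nabla\log\Lambda|$ are at most $C/s$. So $|\Sigma|\leq C\omega(K)$, where $\omega$ is $s^{-2}$ times the weighted area of $\Sigma\cap K\cap\{\mu<e\Lambda\}$. By (d) with $k=I+1$, it suffices to prove that $\omega(\cA)\leq C$ whenever $2\cA$ is stable. As in \cite{Song}, we handle long annuli by means of (c).

\emph{Claim.} There is $Q\geq1/r_0$ with the following property. Let $x\in\Sigma\cap K$ and $\rho=d(p,x)\leq1/Q$. If $B_{Q\rho}(p)\setminus B_{\rho/Q}(p)$ is stable and $B_\rho(p)$ is unstable, then $\mu(x)\geq e\Lambda(x)$.

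Suppose not. Take counterexamples with $Q\to\infty$, and rescale by $\rho^{-1}$ about $p$. By \eqref{curv}, a subsequence converges to a minimal lamination of $\R^3\setminus\{0\}$ whose leaves have stable universal covers. By (c) the leaves are planes, and by embeddedness they are parallel. So $\rho|A|(x)\to0$. Since $s(x)\geq\rho/2$, we get $\limsup\rho\mu(x)<10^{-2}$.

In the rescaled picture the surfaces therefore avoid two balls of radius about $50$ tangent at $x$. Hence only one leaf meets $B_{10}(0)$, and the convergence to it has multiplicity one. By the first variation formula, the area in a small ball about $0$ is controlled by the length of its boundary curve, so no area concentrates at $0$. By Allard's theorem the convergence is smooth in $B_2(0)$. Then $B_\rho(p)$ is stable for large $Q$. This contradiction proves the claim.

Now let $\cA=\{\alpha\leq r<\beta\}$, where $r=d(p,\cdot)$, and let $2\cA$ be stable. On $\cA$ we have $s\geq\min\{r/2,r_0\}$. By Lemma \ref{pack}, $\omega$ gives mass at most $C$ to each of the following:
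\begin{itemize}
\item any dyadic shell of $\cA$;
\item the set $\cA\cap\{r\geq1/Q\}$;
\item the ball $B_{s(p)/2}(p)$.
\end{itemize}
By the claim, $\omega$ vanishes on $\{\max(Q\alpha,s(p))<r<\min(\beta,1)/Q\}$. What remains of $\cA$ is covered by $O(\log Q)$ shells. Thus $\omega(\cA)\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{vol}, the hypersurfaces in question are connected and have uniformly bounded weighted volume. They are complete because they are proper. Theorem \ref{bsw} therefore gives a smoothly convergent subsequence. Its limit is embedded, complete and $f$-minimal, and has $f$-index at most $I$ and finite weighted volume. In particular the limit is proper. By \eqref{mass} every hypersurface in the sequence meets $K$, so the limit is nonempty. Also by \eqref{mass}, the weighted volume outside $B_{2R}(o)$ tends to zero uniformly as $R\to\infty$. So the weighted volumes converge.
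\end{proof}

\section{Estimate on the lower bound of the index}\label{lower}

In this section $M=K$ is closed, $f=0$ and $3\leq n\leq5$, with no assumption on the curvature. Put $P=(1+|A|^2)^{1/2}$. Applying the stable $L^n$ estimate of \cite{SSY} ball by ball would cost a factor equal to the number of sheets. The next lemma avoids this loss.

\subsection{Stability up to a controlled potential}

\begin{lem}\label{almost}
There is a function $V\geq0$ on $\Sigma$ such that
\begin{equation}\label{alm}
\int_\Sigma|A|^2\zeta^2\leq\int_\Sigma|\nabla\zeta|^2+\int_\Sigma(C+V)\zeta^2
\end{equation}
for all Lipschitz functions $\zeta$, and
\begin{equation}\label{Vb}
\int_{\Sigma\cap B_\rho(p)\cap\{s\geq\rho/4\}}V\leq C\rho^{n-2}\qquad(p\in M,\ \rho\leq r_0).
\end{equation}
\end{lem}
\begin{proof}
Let $x\in\Sigma$ and $s=s(x)$. By \eqref{curv} and embeddedness, there are constants $0<\delta\ll\theta\ll1$ with the following property. Let $\mathcal D$ be the intrinsic ball of radius $\theta s$ about $x$. Then every point of $\Sigma\setminus\mathcal D$ within distance $4\delta s$ of $x$ lies on a sheet of $\Sigma$ that is a normal graph over $\mathcal D$. For a suitable choice of normal, its graph function $h$ is positive.

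Both sheets are minimal, so $h$ solves a linear uniformly elliptic equation with coefficients bounded at scale $s$. On the concentric half ball, the Harnack and Schauder estimates give
\[
h\asymp h(x),\qquad s|\nabla h|+s^2|\nabla^2h|\leq Ch.
\]
Expanding the minimal surface equation about $\mathcal D$ then gives, at $x$,
\begin{equation}\label{lin}
\Delta h+(|A|^2+Ric(\nu,\nu))h\leq Ch^2s^{-3}.
\end{equation}

Let $\bar s=\sum s_i\chi_i$, where $\chi_i$ is a standard partition of unity subordinate to the balls $2B_i$. Then $s/2\leq\bar s\leq2s$ and $|\bn^2\bar s|\leq C/s$. By minimality and \eqref{curv}, the function $\delta\bar s$ also satisfies \eqref{lin}, with a larger constant.

Let $u(x)$ be the minimum of $\delta\bar s(x)$ and the first times at which the two normal geodesics from $x$ meet $\Sigma$ again. Locally, $u$ is the minimum of at most three smooth positive functions satisfying \eqref{lin}. So $u$ satisfies \eqref{lin} weakly on all of $\Sigma$. Testing with $\zeta^2/u$ gives \eqref{alm} with $V=Cus^{-3}$.

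By the Harnack inequality, $\Sigma\cap B_{cu(x)}(x)\subset\mathcal D$. On $\mathcal D$ we have $|a|\leq C|\xi|^2/s$. Outside $B_{cu(x)}(x)$, the quotient defining $\mu$ is at most $1/(cu(x))$. Hence $\mu\leq C/u$. Together with $u\leq 2\delta s$, this gives $V\leq C\rho^{-3}\min\{\mu^{-1},\rho\}$ wherever $s\geq\rho/4$. Lemma \ref{pack} now yields \eqref{Vb}.
\end{proof}

\subsection{Simons' inequality}
The refined form of Simons' inequality \cite[\S1]{SSY} states that, for each $\eps>0$,
\[
|A|\Delta|A|+|A|^4\geq(\tfrac2n-\eps)|\nabla|A||^2-C_\eps(1+|A|^2).
\]
It follows that, for each fixed $q\in(1-\frac2n,1)$, there is $C_0=C_0(M,g,q)$ with
\begin{equation}\label{sim}
\Delta P^q\geq-q(|A|^2+C_0)P^q .
\end{equation}
Put $m=(n-2)/(2q)$. At $q=1-\frac2n$ we have $m=\frac n2$, and
\[
\frac{m^2q}{2m-1}=\frac{n(n-2)}{4(n-1)}<1
\]
because $n\leq5$. So we can fix $1-\frac2n<q<q'<1$ and $\vartheta<1$ such that $m>1$ and $m^2q'/(2m-1)<\vartheta$.

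Suppose that $W$ is smooth on an open subset of $\Sigma$ and that
\begin{equation}\label{sub}
\Delta W\geq-q'(|A|^2+C_0)W\quad\text{where }W>0 .
\end{equation}
Let $U=W_+$, and let $\phi$ be Lipschitz with compact support in that subset. Testing \eqref{sub} with $U^{2m-1}\phi^2$ and using Young's inequality gives
\begin{equation}\label{cac}
\int|\nabla(U^m\phi)|^2\leq\vartheta\int|A|^2U^{2m}\phi^2+C\int U^{2m}(\phi^2+|\nabla\phi|^2).
\end{equation}

Take $W=P^q$ and $\phi=1$, so that $U^{2m}=P^{n-2}$, and combine \eqref{cac} with \eqref{alm}. After absorbing $C\int P^{n-2}$ by Young's inequality, we obtain
\begin{equation}\label{glob}
\int_\Sigma P^n\leq C|\Sigma|+C\omega(M),\qquad\text{where }\omega(E)=\int_{\Sigma\cap E}VP^{n-2}.
\end{equation}

\subsection{Stable annuli}
We first fix $r_0$. Choose $\tau>0$ with $0<q-\tau$ and $q+\tau<1$. Let $r=d(p,\cdot)$. Since $\Sigma$ is minimal, for $t>0$ and small $r$ we have
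\[
\Delta r^{-t}\leq-t(n-2-t-Cr^2)r^{-t-2}.
\]
Hence there is $c_0=c_0(n)>0$ such that, if $r_0$ is small,
\begin{equation}\label{bar}
\Delta r^{-t}\leq-c_0r^{-t-2}\quad\text{for }0<r\leq r_0\text{ and }t\in\{q-\tau,q,q+\tau\}.
\end{equation}
Put $\eps_0=\min\{1,\sqrt{c_0/2}\}$. We also require $r_0\leq\eps_0/4$ and $C_0r_0^2<c_0/2$. Then, for $r\leq r_0$,
\begin{equation}\label{flat}
rP\leq\eps_0\quad\Longrightarrow\quad|A|^2+C_0<c_0r^{-2}.
\end{equation}

\begin{lem}\label{ann}
For every $\eps>0$ there is $C_\eps$ such that, whenever $2\cA$ is stable,
\[
\omega(\cA)\leq C_\eps+\int_{\Sigma\cap\cA}(\eps P^n+C_\eps).
\]
\end{lem}
\begin{proof}
Let $\cA=\{\alpha\leq r<\beta\}$. On $\cA$ we have $s\geq\min\{r/2,r_0\}$. By \eqref{curv} and \eqref{Vb}, the part $\{r\geq r_0\}$ has $\omega$-measure at most $C$, so we may assume $\beta\leq r_0$. If $\alpha=0$, then $s\geq\beta$ on $\cA$, and again $\omega(\cA)\leq C$. So assume $\alpha>0$.

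Divide $\Sigma\cap\overline\cA$ into shells $S_j=\Sigma\cap\{2^j\alpha\leq r\leq\min(2^{j+1}\alpha,\beta)\}$. Put $M_j=\sup_{S_j}rP$, with $M_j=0$ if $S_j$ is empty. By \eqref{curv} and \eqref{Vb},
\[
M_j\leq C,\qquad\omega(S_j)\leq CM_j^{n-2}.
\]
Call $S_j$ \emph{curved} if $M_j>\eps_0$, and let $N$ be the number of curved shells.

\emph{Step 1: $\omega(\cA)\leq C(1+N)$.} Let $\Sigma\cap\{\alpha'\leq r\leq\beta'\}$ be a maximal run of shells that are not curved, and set
\[
B=r^{-q}\big((r/\beta')^\tau+(\alpha'/r)^\tau\big).
\]
On the boundary of the run, $P^q\leq B$. In its interior, \eqref{sim}, \eqref{flat} and \eqref{bar} give
\[
\Delta P^q>-c_0r^{-2}P^q,\qquad\Delta B\leq-c_0r^{-2}B .
\]
So $P^q/B$ has no interior maximum, and $(rP)^q\leq(r/\beta')^\tau+(\alpha'/r)^\tau$ throughout the run. The sum of $M_j^{n-2}$ over the run is therefore at most $C$. There are at most $N+1$ runs, and Step 1 follows.

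\emph{Step 2: counting the curved shells.} We truncate $P^q$ by a radial barrier; truncations of $|A|$ at constant levels were used by Bellettini \cite{Bel}. Choose $\lambda>0$ with $\lambda(2/\eps_0)^q\leq1-q/q'$, and put
\[
W=P^q-\lambda r^{-q},\qquad U=W_+ .
\]
By \eqref{sim} and \eqref{bar},
\[
\Delta W\geq-q(|A|^2+C_0)P^q+\lambda c_0r^{-q-2}.
\]
Where $rP\leq\eps_0$, the right side is at least $-q(|A|^2+C_0)W$, by \eqref{flat}. Where $rP\geq\eps_0/2$, we have $W\geq(q/q')P^q$. So \eqref{sub} holds on $\Sigma\cap\cA$.

Let $J\geq1$ be an integer. If $\beta\leq4^J\alpha$, then $N\leq2J+1$. Otherwise, let $\phi$ be a logarithmic cutoff supported in $\overline\cA$, with $\phi=1$ on $\{2^J\alpha\leq r\leq2^{-J}\beta\}$ and $|\nabla\phi|\leq C/(Jr)$. Insert $U^m\phi$ in the stability inequality and use \eqref{cac}. We have $U^{2m}\leq P^{n-2}$, and $r^{-1}\leq CP$ on $\{U>0\}$. Therefore
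\[
\int|A|^2U^{2m}\phi^2\leq C\int_{\Sigma\cap\cA}\big(P^{n-2}+J^{-2}P^n\big).
\]

Consider a curved shell such that $\phi=1$ on it and on its two neighbours. This excludes at most $CJ$ shells. It contains a point with $rP>\eps_0$. By \eqref{curv}, $rP\geq\eps_0/2$ on an intrinsic ball of radius $cr$ about that point, and this ball has volume at least $cr^n$. On it $P\geq2$ and $U\geq(q/q')P^q$, so $|A|^2U^{2m}\geq cr^{-n}$. These balls have bounded overlap, and each contributes at least $c$ to the left side. Hence, in either case,
\[
N\leq CJ+C\int_{\Sigma\cap\cA}\big(P^{n-2}+J^{-2}P^n\big).
\]
Take $J$ large, apply Young's inequality to $P^{n-2}$, and use Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tot}]
Apply (d) to $\omega$ with $k=2I+2$. At least half of the doubled annuli are stable. Summing Lemma \ref{ann} over these gives
\[
\omega(M)\leq C_\eps(1+I+|\Sigma|)+C\eps\int_\Sigma P^n .
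\]
Insert this in \eqref{glob} and fix $\eps$ small. Since $|\Sigma|\geq c$ by the monotonicity formula, we conclude that
\[
\int_\Sigma P^n\leq C(|\Sigma|+I).
\]
Finally, embed $M$ isometrically in a Euclidean space. There the second fundamental form of $\Sigma$ has norm at most $CP$. By the Chern--Lashof inequality \cite{ChL}, the total absolute curvature of a closed submanifold bounds the sum of its Betti numbers over any field. Thus $\sum_jb_j(\Sigma)\leq C\int_\Sigma P^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smn}]
Apply Theorem \ref{tot} in the metric $\tilde g$, and bound the volume by Theorem \ref{vol}. This gives both upper bounds. The inequality $\ind_f(\Sigma)\leq C\int_\Sigma(1+|A|^n)\,dv$ is the Cheng--Tysk estimate \cite{CT} in the metric $\tilde g$, as in \cite[\S4]{BSW}, and the volume of $\Sigma$ is bounded below by monotonicity. If $\Sigma$ is two-sided, the variation field $\nu$ has negative second variation, so $\ind_f(\Sigma)\geq1$.
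\end{proof}

\end{document}
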